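\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\hm}{h_{\mathrm{metr}}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
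\DeclareMathOperator{\dist}{dist}

\title[Metric entropy in higher dimensions]{Flexibility and rigidity of the metric entropy in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the metric and topological entropies of geodesic flows on closed negatively curved manifolds of fixed volume and dimension at least three. On real and complex hyperbolic manifolds, the metric entropy can be made arbitrarily small while the topological entropy stays arbitrarily close to its minimum. On quaternionic and Cayley hyperbolic manifolds this is impossible. For a general metric, we show that the obstruction to collapsing the metric entropy is Petrunin's cosectional curvature. We also prove that, in contrast with surfaces, the metric entropy is bounded away from zero in every conformal class.
\end{abstract}

\maketitle

\section{Introduction}

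Katok's flexibility program asks which values dynamical invariants can take once the known general restrictions are accounted for. Its model case concerns the geodesic flow of a negatively curved metric $g$ of fixed volume, its topological entropy $\htop(g)$, and its metric entropy $\hm(g)$ with respect to the Liouville measure.

For surfaces the answer is known. Let $h_0$ be the common value of the two entropies in constant curvature. Katok \cite{Katok} proved that $0<\hm<h_0<\htop$ for all other metrics, and Erchenko and Katok \cite{EK} realized every such pair. Barthelm\'e and Erchenko \cite{BE1,BE2} then showed that the metric entropy can be made arbitrarily small even in a fixed conformal class.

In higher dimensions, a locally symmetric metric still minimizes $\htop$ \cite{BCG1}, but it need not maximize $\hm$ \cite{Flaminio}. Much work has been devoted to the equality $\hm=\htop$ (see \cite{Humbert} and the recent preprint \cite{OAI}). To our knowledge, it was not known how small the metric entropy can be. We show that the answer depends on the geometry.

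\begin{thmintro}[Corollary~\ref{cor:flex} and Theorem~\ref{thm:corner}]\label{A}
Let $(M,g_0)$ be a closed locally symmetric manifold of negative curvature and dimension $n\geq3$, and let $h_0=\htop(g_0)=\hm(g_0)$.
\begin{enumerate}
\item Suppose that $g_0$ is real or complex hyperbolic. For every $x\in(0,h_0]$ and $\eps>0$, there is a negatively curved metric $g$ on $M$, with the same volume as $g_0$, such that
\[ \hm(g)=x\quad\text{and}\quad \htop(g)<h_0+\eps. \]
\item Suppose that $g_0$ is quaternionic or Cayley hyperbolic, with $n\geq8$. There is $\eps>0$ such that every non-positively curved metric $g$ on $M$, with the same volume as $g_0$, satisfies
\[ \hm(g)\geq\eps\quad\text{or}\quad\htop(g)\geq h_0+\eps. \]
\end{enumerate}
\end{thmintro}

Thus the pair $(\hm,\htop)$ can approach the corner $(0,h_0)$ exactly when $\pi_1(M)$ does not have Kazhdan's property (T). No curvature bound other than the sign is assumed in (2), and $g$ is not assumed to be close to $g_0$.

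Behind this dichotomy is a pointwise condition on the curvature tensor $R_g$. Let $\cC$ be the convex cone generated by the tensors $-\omega\otimes\omega$, where $\omega$ is a decomposable $2$-form. These generators are the curvature tensors of $\mathbb H^2\times\R^{n-2}$. Following Petrunin \cite{Petrunin}, we say that $g$ has \emph{non-positive cosectional curvature} if $R_g\in\cC$ everywhere, and \emph{negative cosectional curvature} if $R_g$ is everywhere in the interior of $\cC$.

\begin{thmintro}[Corollaries~\ref{cor:flex} and \ref{cor:C0}]\label{B}
Let $g$ be a negatively curved metric on a closed manifold.
\begin{enumerate}
\item If $g$ has negative cosectional curvature, then it is a $C^0$ limit of negatively curved metrics $g_k$ with $\hm(g_k)\to0$.
\item If $g$ is a $C^0$ limit of non-positively curved metrics $g_k$ with $\hm(g_k)\to0$, then $g$ has non-positive cosectional curvature.
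\end{enumerate}
\end{thmintro}

Part (1) applies to every negatively curved metric in dimension three, and to every sufficiently pinched one in any dimension. By part (2), on a quaternionic or Cayley hyperbolic manifold, $\hm$ is bounded away from zero in a $C^0$ neighborhood of \emph{every} negatively curved metric (Corollary~\ref{cor:C0}).

Our construction works in families. This lets us recover, in finite covers, almost all of the region found by Erchenko and Katok.

\begin{thmintro}[Theorem~\ref{thm:strip}]\label{C}
Let $M$ be a closed real hyperbolic manifold of dimension $n\geq3$, and let $\eps>0$. There is a finite cover of $M$ on which every pair $(x,y)$ with $0<x\leq n-1-\eps$ and $y>n-1$ equals $(\hm(g),\htop(g))$ for a negatively curved metric $g$ with the hyperbolic volume.
\end{thmintro}

Finally, the conformal flexibility theorem of Barthelm\'e and Erchenko \cite[Theorem~6.1]{BE2} fails in every conformal class as soon as $n\geq3$. As in \cite{BE2}, we write $[\sigma]^{\leq}_A$ for the set of smooth non-positively curved metrics of volume $A$ that are conformally equivalent to $\sigma$.

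\begin{thmintro}[Theorem~\ref{thm:conformal}]\label{D}
Let $\sigma$ be a non-flat, non-positively curved metric on a closed manifold of dimension $n\geq3$, and let $A>0$. Then
\[ \inf_{g\in[\sigma]^{\leq}_A}\hm(g)>0. \]
\end{thmintro}

\subsection{Polyhedral metrics and concentration of curvature}

On surfaces, small metric entropy is obtained by smoothing flat metrics with conical singularities \cite{EK,BE2}. Petrunin \cite{Petrunin} introduced cosectional curvature to study polyhedral approximations with a curvature bound, and our use of $\cC$ comes from his work. Real hyperbolic manifolds carry non-positively curved polyhedral metrics \cite{CDM}. However, in high dimensions a non-positively curved polyhedral manifold may carry no smooth metric of non-positive curvature, and Davis, Okun and Zheng speculated that complex hyperbolic manifolds have no such polyhedral metric (see \cite[Section 1.3]{DOZ} for both points).

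We therefore avoid polyhedra. We move the curvature directly into many thin tubes of codimension two, which most geodesics miss. The radius of the tubes has to be chosen in a window: thicker tubes are hit too often, and thinner ones create errors of positive curvature that we cannot absorb.

For the converse, small metric entropy forces the curvature to concentrate on a set of small volume. We pull the curvature back by a harmonic map, and use the second Bianchi identity to show that only tensors in $\cC$ can concentrate. The principle that concentration is governed by a wave cone is that of De Philippis and Rindler \cite{DR}, and of the vanishing mass conjecture of Bouchitt\'e (see \cite{GR}). We prove the statement that we need, Lemma~\ref{lem:heat}, by adapting the subharmonicity argument of Stein and Weiss \cite{SW}.

Theorem~\ref{A}(2) also requires a stability property of the inequality of Besson, Courtois and Gallot. Song \cite{Song} proved a stability theorem for real hyperbolic manifolds. We need a different statement, which we prove in Lemma~\ref{lem:lipschitz}.

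\subsection{Organization of the paper}
Section~\ref{s:prelim} collects facts about the Riccati equation and the cone $\cC$. The flexibility results are proved in Section~\ref{s:flex}, and the obstruction in Section~\ref{s:obstruction}. In Section~\ref{s:corner} we treat metrics of almost minimal topological entropy, and in Section~\ref{s:conformal} metrics in a fixed conformal class. Section~\ref{s:questions} lists what we leave open.

\section{Curvature and the metric entropy}\label{s:prelim}

Manifolds are closed and connected, and metrics are smooth. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{The Riccati equation}
Let $g$ be non-positively curved, with geodesic flow $\varphi_t$ and Liouville probability measure $\lambda$. For a unit vector $v$, put $R_v=R(\cdot,v)v$ and $\kappa(v)=-\Ric(v,v)\geq0$. Let $H(v)\geq0$ be the trace of the second fundamental form of the unstable horosphere. That form is positive semidefinite and solves the Riccati equation, so along the flow
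\begin{equation}\label{riccati}
\kappa-H^2\leq H'\leq\kappa-\frac{H^2}{n-1}.
\end{equation}
By Pesin's formula (see \cite{FM}) and by \cite{BW},
\begin{equation}\label{pesin}
\hm(g)=\int H\,d\lambda\geq\int\tr\sqrt{-R_v}\,d\lambda(v).
\end{equation}
In particular, $\hm$ is continuous along smooth families of negatively curved metrics. The topological entropy equals the volume entropy \cite{Manning}, so it is continuous in the $C^0$ topology.

\begin{lemma}\label{lem:riccati}
For every $T>0$,
\[ H(v)\leq\frac{n-1}{T}+\int_{-T}^0\kappa(\varphi_tv)\,dt,\qquad \int H^2d\lambda\leq(n-1)\int\kappa\,d\lambda, \]
\[ \int_0^1\kappa(\varphi_tv)\,dt\leq H(\varphi_1v)\exp\int_0^1H(\varphi_tv)\,dt. \]
\end{lemma}

\begin{proof}
The function $y(t)=H(\varphi_tv)-\int_{-T}^t\kappa$ is non-increasing, and $y'\leq-y^2/(n-1)$ while $y>0$. This gives the first inequality. For the second, integrate \eqref{riccati} against $\lambda$. For the third, note that $(He^{\int_0^tH})'\geq\kappa$ for $t\geq0$.
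\end{proof}

\subsection{Cosectional curvature}
Let $V$ be the space of algebraic curvature tensors on $\R^n$. We identify $\mu\in V$ with its biquadratic form $\mu(X,Y)$, normalized so that $R_g(X,Y)$ is the sectional curvature when $X,Y$ are orthonormal. We write $\mu\leq0$ if this form is non-positive, and we put $m(\mu)=-\Scal(\mu)$. If $\mu\leq0$, then $|\mu|\leq Cm(\mu)$.

For a decomposable $2$-form $\omega$, write $\omega^2(X,Y)=\omega(X,Y)^2$. These tensors span $V$. The cone $\cC=\{-\sum\omega_j^2\}$ is closed and $GL_n$-invariant, and $m>0$ on $\cC\setminus\{0\}$. The tensor $E(X,Y)=-|X\wedge Y|^2$ is an average of the generators over the whole Grassmannian, so it is an interior point of $\cC$. For $n=3$ all $2$-forms are decomposable, and $\cC=\{\mu\leq0\}$.

\begin{definition}
A metric $g$ is \emph{split} if there are finitely many submersions $\Phi_j\colon O_j\to\R^2$, defined on open subsets of $M$, and functions $0\leq a_j\in C_c^\infty(O_j)$, such that
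\[ R_g=-\sum_ja_j\,\omega_j^2,\qquad\omega_j=\Phi_j^*(dx\wedge dy). \]
A smooth family $(g_t)_{t\in[0,1]}$ is split if this holds with fixed $\Phi_j$ and with $a_j\in C_c^\infty(O_j\times[0,1])$.
\end{definition}

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item Smooth families of metrics of negative cosectional curvature are split.
\item Complex hyperbolic metrics are split.
\item The curvature tensors of the quaternionic hyperbolic spaces of dimension at least $8$ and of the Cayley hyperbolic plane are not in $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At a given point and parameter, an interior element of $\cC$ can be written $-\sum c_j\omega_j^2$, where all $c_j>0$ and the $\omega_j^2$ span $V$. Extend each $\omega_j$ as $\Phi_j^*(dx\wedge dy)$. Nearby, the $\omega_j^2$ still span, so the curvature tensor has such an expression with smooth positive coefficients. Conclude with a partition of unity.

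(2) The tensors $(i\xi\wedge\bar\xi)^2$, for $(1,0)$-covectors $\xi$, span the space of K\"ahler curvature tensors. Their average over the unit sphere is unitarily invariant, so it is a positive multiple of $-R_g$. Hence $-R_g$ is in the relative interior of the cone that they generate. Now argue as in (1), with holomorphic $\Phi_j$.

(3) Normalize the curvature to lie in $[-4,-1]$, and view $R$ as an operator on $\Lambda^2$. If $-R=\sum c_j\omega_j\otimes\omega_j$ with $c_j\geq0$ and $\omega_j$ unit and decomposable, then
\[ \tr R^2=\sum c_j\langle-R\omega_j,\omega_j\rangle\leq4\sum c_j=4\tr(-R). \]
But the non-zero eigenvalues of $-R$ are $4$ and $n\geq 8$ in the quaternionic case, and $8$ in the Cayley case \cite{BK}. So $\tr R^2>4\tr(-R)$.
\end{proof}

We will often compute in a chart. For a symmetric $2$-tensor $G$ and constant vector fields $X,Y$, set
\[ \cL G(X,Y)=\partial_X\partial_YG(X,Y)-\tfrac12\partial_X^2G(Y,Y)-\tfrac12\partial_Y^2G(X,X). \]
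If $\Gamma$ denotes the covector-valued Christoffel symbols of the first kind of $g$, which are linear in the first derivatives of $g$, then
\begin{equation}\label{chart}
R_g(X,Y)=\cL g(X,Y)+|\Gamma(X,Y)|_g^2-\langle\Gamma(X,X),\Gamma(Y,Y)\rangle_g.
\end{equation}

\section{Flexibility of the metric entropy}\label{s:flex}

\begin{theorem}\label{thm:flex}
Let $(g_t)_{t\in[0,1]}$ be a split family of negatively curved metrics, and let $\eps>0$. There is a smooth family $(g_{t,s})_{t,s\in[0,1]}$ of negatively curved metrics such that
\[ g_{t,0}=g_t,\qquad\|g_{t,s}-g_t\|_{C^0}<\eps,\qquad\hm(g_{t,1})<\eps. \]
\end{theorem}

The proof uses two periodic functions on the plane. The first concentrates the curvature, and the second absorbs the errors. For a large integer $N$ and $z\in\R^2$, put
\[ r_0=N^{-9/4},\qquad\varrho(z)=r_0+\dist(z,N^{-1}\Z^2),\qquad\gamma=N^{-2}\varrho^{-1},\qquad\beta=N^{-1}\varrho^{-3/4}. \]
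Since $\varrho\geq r_0$, we have
\begin{equation}\label{window}
\gamma+\gamma^2\leq2N^{-3/16}\beta.
\end{equation}
The mean of $\beta$ over a period is $O(N^{-1/4})$.

\begin{lemma}\label{lem:profiles}
There are smooth $N^{-1}\Z^2$-periodic functions $U,W$ such that:
\begin{enumerate}
\item $\Delta U=p-1$, where $p\geq0$ has mean $1$ and is supported in the $r_0$-neighborhood of $N^{-1}\Z^2$;
\item $|U|\leq CN^{-2}\log N$ and $|\nabla U|\leq C\gamma$;
\item $|W|+|\nabla W|\leq CN^{-5/4}$ and $(c\beta-CN^{-1/4})\mathrm{Id}\leq\nabla^2W\leq C\beta\,\mathrm{Id}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a $\Z^2$-periodic solution of $\Delta F=\delta_{\Z^2}-1$. Near $0$, it is the sum of $\frac1{2\pi}\log|z|$ and a smooth function. Mollify $F$ at scale $Nr_0$ to get $\tilde F$, and put $U(z)=N^{-2}\tilde F(Nz)$.

Let $\chi$ be a cutoff equal to $1$ on $\{|z|\leq1/4\}$ and supported in $\{|z|<1/2\}$. Let $W$ be the periodic extension of $N^{-1}(|z|^2+r_0^2)^{5/8}\chi(Nz)$. Where $|z|\leq1/(4N)$, both eigenvalues of $\nabla^2W$ are comparable to $\beta$. On the rest of the period, $\beta$ is comparable to $N^{-1/4}$ and $\nabla^2W=O(N^{-1/4})$.
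\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
All estimates are uniform in $t$, so we write $g=g_t$ and $R=R_g$. Choose $b_j\in C_c^\infty(O_j)$ with $0\leq b_j\leq1$ and $b_j=1$ on $\supp a_j$. Fix $\tau\in(0,1)$. For $\sigma=s(1-\tau)$, define
\[ \hat g=g_{t,s}=g+\sigma\sum_j(h_j+h_j'),\qquad h_j=2a_j(U\circ\Phi_j)\,\Phi_j^*(dx^2+dy^2),\qquad h_j'=2b_j(W\circ\Phi_j)\,g. \]
Then $\hat g\to g$ uniformly as $N\to\infty$. Below, $o(1)$ refers to this limit, and constants do not depend on $N$, $s$ or $\tau$.

\emph{Step 1: the curvature.} Work in a finite atlas, and let $X,Y$ be $g$-orthonormal at the point under consideration. Put
\[ x_j=d\Phi_jX,\qquad y_j=d\Phi_jY,\qquad n_j=|x_j|^2+|y_j|^2. \]
Write $p_j=p\circ\Phi_j$ and $\beta_j=b_j\cdot(\beta\circ\Phi_j)$. Let $\gamma_j=\gamma\circ\Phi_j$ on $\supp a_j$, and $\gamma_j=0$ elsewhere.

We expand $\cL h_j(X,Y)$ by the Leibniz rule. The terms containing $\nabla^2U$ add up to
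\[ 2a_j\Big(\nabla^2U(x_j,y_j)\langle x_j,y_j\rangle-\tfrac12\nabla^2U(x_j,x_j)|y_j|^2-\tfrac12\nabla^2U(y_j,y_j)|x_j|^2\Big)=-a_j\,\Delta U\,\omega_j(X,Y)^2. \]
Each term containing $\nabla U$ has at least two factors among $x_j,y_j$. Indeed, either both derivatives fall on $U\circ\Phi_j$ and $\Phi_j^*(dx^2+dy^2)$ provides two such factors, or $U\circ\Phi_j$ provides one and $\Phi_j^*(dx^2+dy^2)$ keeps at least one. The remaining terms are $o(1)$. Therefore
\[ \cL h_j(X,Y)=a_j(1-p_j)\,\omega_j(X,Y)^2+O(\gamma_jn_j)+o(1). \]
Similarly,
\[ \cL h_j'(X,Y)=-b_j\big(\nabla^2W(x_j,x_j)+\nabla^2W(y_j,y_j)\big)+o(1). \]

In the Christoffel symbols of $h_j$, evaluated on $(X,X)$, $(X,Y)$ or $(Y,Y)$, each term containing $\nabla U$ again has two factors among $x_j,y_j$. So, on these pairs, the symbols of $\hat g$ and $g$ differ by $\sigma O(\sum\gamma_jn_j)+o(1)$. As the $n_j$ are bounded, the quadratic terms of \eqref{chart} change by $\sigma O(\sum(\gamma_j+\gamma_j^2)n_j)+o(1)$.

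By \eqref{window} and Lemma~\ref{lem:profiles}(3), these errors are absorbed by $\sigma\sum\cL h_j'$ when $N$ is large. Since $\sum a_j\omega_j^2=-R$, we obtain
\begin{equation}\label{twosided}
-C\sum_j(a_jp_j+\beta_j)-o(1)\leq R_{\hat g}(X,Y)-(1-\sigma)R(X,Y)\leq o(1).
\end{equation}
As $1-\sigma\geq\tau$, all the metrics $g_{t,s}$ are negatively curved for large $N$.

\emph{Step 2: the entropy.} Take $s=1$, and let $\kappa$, $H$, $\lambda$, $\varphi_t$ refer to $\hat g$. By \eqref{twosided},
\[ \kappa\leq C\tau+o(1)+C\sum_j(a_jp_j+\beta_j). \]
The $\Phi_j$ are submersions, so $\int a_jp_j\leq C$ and $\int\beta_j=o(1)$. In particular, $\int H^2d\lambda\leq C$ by Lemma~\ref{lem:riccati}.

Let $\mathcal T$ be the union of the supports of the $a_jp_j$. Its $r_0$-neighborhood has volume at most $CN^2r_0^2$. Fix $T\geq1$, and let $\mathcal B$ be the set of unit vectors whose geodesic meets $\mathcal T$ during $[-T,0]$. Such a geodesic spends time at least $r_0$ in that neighborhood during $[-T,1]$. Since $\lambda$ is invariant,
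\[ \lambda(\mathcal B)\leq CTN^2r_0=CTN^{-1/4}. \]
We apply the Cauchy--Schwarz inequality on $\mathcal B$, and the first inequality of Lemma~\ref{lem:riccati} on its complement. This gives
\[ \hm(\hat g)\leq C\lambda(\mathcal B)^{1/2}+\frac{n-1}T+T\big(C\tau+o(1)\big). \]
Choose $T=\tau^{-1/2}$ with $\tau$ small, and then $N$ large.
\end{proof}

\begin{corollary}\label{cor:flex}
Theorem~\ref{A}(1) and Theorem~\ref{B}(1) hold.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:cone}, Theorem~\ref{thm:flex} applies to the constant family in each case. This proves Theorem~\ref{B}(1). For Theorem~\ref{A}(1), rescale the path $s\mapsto g_{t,s}$ to constant volume. It stays $C^0$ close to $g_0$, so $\htop$ stays close to $h_0$. Meanwhile, $\hm$ varies continuously from $h_0$ to an arbitrarily small value.
\end{proof}

To increase the topological entropy, we shrink a closed geodesic, as in \cite[Section 2]{EK}.

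\begin{theorem}\label{thm:strip}
Theorem~\ref{C} holds.
\end{theorem}

\begin{proof}
Let $a\in\pi_1(M)$ generate the stabilizer of its axis. The group $\langle a\rangle$ is a centralizer in a residually finite group, so it is an intersection of subgroups of finite index. Hence there are covers $M'$ of arbitrarily large volume in which the closed geodesic of $a$ lifts to a simple one of the same length, with an embedded tube of radius $3$. In the tube, the metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$, where $d\theta^2$ is the metric of $S^{n-2}$.

We have $\cosh r<r\sinh r$ at $r=5/2$. So, for every small $\delta>0$, there is a smooth even function $w$ with $w''>0$, $w(0)=\delta$, and $w=\cosh$ for $r\geq5/2$. Define $g_t$ by replacing $\cosh r$ with $w_t=(1-t)\cosh+tw$. In the tube, the curvature operator is diagonal in a basis $e_i\wedge e_j$, with negative eigenvalues $-1$, $-w_t''/w_t$ and $-w_t'\coth r/w_t$. Thus $g_t$ has negative cosectional curvature.

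The volume of the tube is bounded independently of $t$, $\delta$ and $M'$. By \eqref{pesin}, we can therefore fix $M'$ so large that, after rescaling to the hyperbolic volume, $\hm(g_t)>n-1-\eps$ for all $t$ and $\delta$.

Choose $b\in\pi_1(M')$ that generates a free group of rank two together with a power $a'$ of $a$. At a point of the core of the tube, $a'$ and $b$ are represented by loops of $g_1$-length at most $C\delta$ and $C$. Counting the products of the elements $(a')^ib$, $0\leq i\leq1/\delta$, gives $\htop(g_1)\geq c\log(1/\delta)$.

Given $(x,y)$, take $\delta$ so small that the rescaled $g_1$ has $\htop>y$. Apply Theorem~\ref{thm:flex} with a small enough error, and rescale. Then $\hm>x$ for $s=0$ and $\hm<x$ for $s=1$, while $\htop<y$ for $t=0$ and $\htop>y$ for $t=1$. The Poincar\'e--Miranda theorem gives a parameter where $(\hm,\htop)=(x,y)$.
\end{proof}

\section{An obstruction to small metric entropy}\label{s:obstruction}

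\begin{theorem}\label{thm:obstruction}
Let $g$ be a negatively curved metric on $M$, and let $g_k$ be non-positively curved metrics with $\vol(g_k)\to\vol(g)$. Let $f_k\colon(M,g)\to(M,g_k)$ be harmonic maps homotopic to the identity, and suppose that $f_k^*g_k\to g$ in $L^1$. If $\hm(g_k)\to0$, then $R_g\in\cC$ everywhere.
\end{theorem}

We start with two lemmas on the flat second Bianchi identity. For $\nu\colon\R^n\to V$, put
\[ (\cA\nu)_{iabcd}=\partial_i\nu_{abcd}+\partial_a\nu_{bicd}+\partial_b\nu_{iacd}, \]
and write $\cA=\sum A_i\partial_i$. Then $\cA\cL G=0$ for every $G$. The \emph{wave cone} $\Lambda$ is the closed set of $\mu\in V$ such that $\sum\xi_iA_i\mu=0$ for some $\xi\neq0$.

\begin{lemma}\label{lem:wave}
If $\mu\in\Lambda$ and $\Ric\mu\leq0$, then $\mu\in\cC$.
\end{lemma}

\begin{proof}
We may take $\xi=e^1$. Then $\mu_{abcd}=0$ whenever $a,b\neq1$. So $\mu=\sum_{a\geq2}t_a(e^1\wedge e^a)^2$ in a suitable orthonormal basis, and $t_a=\Ric\mu(e_a,e_a)\leq0$.
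\end{proof}

\begin{lemma}\label{lem:heat}
Let $K\subset\{m=1\}$ be compact and convex, and let $\ell$ be a linear form on $V$ that is negative on $K\cap\Lambda$. Let $\nu_k$ be smooth maps from a ball $D\subset\R^n$ to the cone over $K$. Suppose that:
\begin{enumerate}
\item $\cA\nu_k=0$, $m(\nu_k)\geq c>0$, and $\nu_k$ is bounded in $L^1$;
\item $\nu_k$ converges in distributions to a continuous map $\nu$;
\item there is a compact set $F\subset\{m>0,\ \ell<0\}$ such that $\vol\{\nu_k\notin F\}\to0$.
\end{enumerate}
Then $\ell(\nu)\leq0$ on $D$.
\end{lemma}

\begin{proof}
For $m=m(\mu)>0$, write $z=\mu/m$. Choose $\eps>0$ so that $q(z)=\ell(z)+\eps|z|^2$ is negative for $\mu\in F$ and for $\mu\in K\cap\Lambda$. Put $\phi=q_+^3$. For an exponent $p\in(0,1)$ to be chosen, consider the $C^2$ function
\[ \Psi(\mu)=m^p\phi(z). \]
Along a straight line in $V$, with $a=\dot m/m$, we have $\ddot z=-2a\dot z$. Hence
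\[ \ddot\Psi=m^p\Big[D^2\phi(\dot z,\dot z)-(1-p)\big(pa^2\phi+2aD\phi\cdot\dot z\big)\Big]. \]
On $K$, we have $D^2\phi\geq6\eps q_+^2\,\mathrm{Id}$ and $\phi+|D\phi|\leq Cq_+^2$.

Let $\mu=mz$ be a smooth map into the cone over $K$. Then
\[ \cA\mu=\sum\partial_im\,A_iz+m\sum A_i\partial_iz. \]
The compact set $K\cap\{q\geq0\}$ is disjoint from $\Lambda$, so $|\sum\xi_iA_iz|\geq c|\xi|$ on it. Thus $|\nabla m|/m\leq C(|\nabla z|+|\cA\mu|/m)$ wherever $q(z)\geq0$. Fixing $p$ close enough to $1$, we get
\begin{equation}\label{subsolution}
\begin{aligned}
\sum_iD^2\Psi(\partial_i\mu,\partial_i\mu)&\geq m^pq_+^2\Big[6\eps|\nabla z|^2-C(1-p)\Big(|\nabla z|^2+\frac{|\cA\mu|^2}{m^2}\Big)\Big]\\
&\geq-Cm^{p-2}|\cA\mu|^2.
\end{aligned}
\end{equation}

Let $D'\Subset D$ be a ball, and let $0\leq\chi\in C_c^\infty(D)$ be equal to $1$ near $\overline{D'}$. Put $\nu_{k,t}=e^{t\Delta}(\chi\nu_k)$. It takes values in the cone over $K$, and $m(\nu_{k,t})\geq c$ on $D'\times(0,1]$. Moreover, $\cA\nu_{k,t}=e^{t\Delta}(\sum\partial_i\chi\,A_i\nu_k)$ is uniformly bounded on $D'\times(0,1]$, because $\nabla\chi$ vanishes near $\overline{D'}$. By \eqref{subsolution},
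\[ (\partial_t-\Delta)\Psi(\nu_{k,t})\leq C\quad\text{on }D'\times(0,1]. \]
Since $\Psi(\nu_{k,t})\leq Cm(\nu_{k,t})^p$ is bounded in $L^1(D')$, for every $0\leq\zeta\in C_c^\infty(D')$ we obtain
\[ \int\zeta\,\Psi(\nu_{k,t})\leq\int\zeta\,\Psi(\nu_k)+C_\zeta t. \]
The functions $\Psi(\nu_k)$ are bounded in $L^{1/p}$ and vanish where $\nu_k\in F$. As $p<1$, they tend to $0$ in $L^1$. Letting $k\to\infty$ and then $t\to0$ gives $\Psi(\nu)=0$, and so $\ell(\nu)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Put $G_k=f_k^*g_k$ and $B_k=\nabla df_k$. For a symmetric vector-valued form $B$, write $(B\wedge B)(X,Y)=\langle B(X,X),B(Y,Y)\rangle-|B(X,Y)|^2$. Consider
\[ \mu_k=f_k^*R_{g_k}+B_k\wedge B_k. \]
Since $f_k^*R_{g_k}\leq0$ and $\tr B_k=0$, there is $C_1$, depending only on $n$, such that
\begin{equation}\label{mucone}
\Ric\mu_k\leq0,\qquad|B_k|^2\leq m(\mu_k),\qquad|\mu_k|\leq C_1m(\mu_k).
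\end{equation}
Here all contractions are taken with $g$. We may assume that $|E|\leq C_1m(E)$ as well.

\emph{Step 1: $\mu_k$ is bounded in $L^1$ and tends to $0$ in measure.} The Bochner formula of Eells and Sampson \cite{ES} reads
\[ \tfrac12(\Delta G_k)(X,X)=-\Ric\mu_k(X,X)+G_k(\Ric_gX,X). \]
Its trace gives $\Delta\tr G_k\geq-C\tr G_k$, so the $G_k$ are uniformly bounded. Integrating the trace gives $\int m(\mu_k)\leq C$. Hence $\Delta G_k$ is bounded in $L^1$, the sequence $G_k$ is precompact in $W^{1,1}$, and $\nabla G_k\to0$ in $L^1$. Now
\[ 2\langle B_k(X,Y),df_kZ\rangle=\nabla_XG_k(Y,Z)+\nabla_YG_k(X,Z)-\nabla_ZG_k(X,Y), \]
and $df_k$ is almost an isometry outside a set of small measure. So $B_k\to0$ in measure.

By \eqref{pesin}, $\int|R_{g_k}|^{1/2}d\vol_{g_k}\to0$. Thus, for $\eta>0$, the $g_k$-volume of $Z_k=\{|R_{g_k}|>\eta\}$ tends to $0$. Since $f_k$ is onto, the area formula gives
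\[ \int_{f_k^{-1}Z_k}|\Jac f_k|\leq\vol_{g_k}(Z_k)+\int_M|\Jac f_k|-\vol(g_k)\longrightarrow0. \]
As $|\Jac f_k|\to1$ in $L^1$, the volume of $f_k^{-1}Z_k$ tends to $0$. So $f_k^*R_{g_k}\to0$, and hence $\mu_k\to0$, in measure.

\emph{Step 2: the limit.} Suppose that $R_g(x_0)\notin\cC$. Separating it from $\cC$ and subtracting a small multiple of $m$, we find a linear form $\ell$ with $\ell(R_g(x_0))>0$ and $\ell<0$ on $\cC\setminus\{0\}$. Let
\[ K_\delta=\{\mu\in V:\ m(\mu)=1,\ |\mu|\leq C_1+\delta,\ \Ric\mu\leq\delta\,\mathrm{Id}\}. \]
By Lemma~\ref{lem:wave} and compactness, we can fix $\delta>0$ so that $\ell<0$ on $K_\delta\cap\Lambda$. Fix also $\theta>0$ with $\ell(R_g(x_0)+\theta E)>0$.

Use normal coordinates on the ball $D$ of radius $\rho$ about $x_0$. Let $B_k'$ be the Hessian of $f_k$ for the flat connection of the chart, so that $|B_k'-B_k|\leq C\rho$. Differentiating $G_k=\langle df_k,df_k\rangle$ twice gives the Gauss equation $\cL G_k=f_k^*R_{g_k}+B_k'\wedge B_k'$. Therefore $\nu_k=\cL G_k+\theta E$ satisfies $\cA\nu_k=0$ and
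\[ |\nu_k-\mu_k-\theta E|\leq C\rho(1+|B_k|)\leq C\rho(1+m(\mu_k)). \]
The metric $g$ is Euclidean up to $O(\rho^2)$. So, by \eqref{mucone}, $\nu_k$ is within $C\rho(1+m(\mu_k))$ of an element of the cone over $K_0$ on which $m$ takes the value $m(\mu_k)+\theta m(E)$. For $\rho$ small and independent of $k$, it follows that $\nu_k$ lies in the cone over $K_\delta$ and that $m(\nu_k)\geq c$.

By Step 1, $\nu_k$ is bounded in $L^1$, and it lies in the closed ball $F$ of radius $C\rho$ about $\theta E$ outside a set whose measure tends to $0$. For small $\rho$, we have $F\subset\{m>0,\ \ell<0\}$. Finally, $\nu_k\to\cL g+\theta E$ in distributions, and $\cL g(x_0)=R_g(x_0)$ by \eqref{chart}. Lemma~\ref{lem:heat} gives $\ell(R_g(x_0)+\theta E)\leq0$, a contradiction.
\end{proof}

The next lemma provides the harmonic maps. Its proof uses Katok's averaging argument \cite{Katok}.

\begin{lemma}\label{lem:harmonic}
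Let $g$ be negatively curved, and let $g_k$ be non-positively curved. Suppose that there are $(1+o(1))$-Lipschitz maps $(M,g)\to(M,g_k)$ homotopic to the identity. Suppose also that either $g_k\to g$ in $C^0$, or $g$ is locally symmetric and $\htop(g_k)\to\htop(g)$. Then there are harmonic maps $f_k\colon(M,g)\to(M,g_k)$, homotopic to the identity, with $f_k^*g_k\to g$ in $L^1$.
\end{lemma}

\begin{proof}
By \cite{ES}, there is a smooth harmonic map $f_k$ minimizing the energy in the homotopy class of the identity. With $\lambda$ the Liouville measure of $g$, it satisfies $\int|df_kv|^2d\lambda\leq1+o(1)$. Put $a_k=\int|df_kv|\,d\lambda$. It suffices to show that $a_k\geq1-o(1)$, since then $|df_kv|\to1$ in $L^2(\lambda)$.

Let $d_k$ be the distance of $g_k$ on $\widetilde M$. The lift of $f_k$ is at bounded distance from the identity. By ergodicity, almost every $g$-geodesic $c$ therefore satisfies
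\[ \limsup_{t\to\infty}\frac{d_k(c(0),c(t))}t\leq a_k. \]
If $g_k\to g$ in $C^0$, this gives the claim. If $g$ is locally symmetric, fix a typical point and $\eta>0$. For large $t$, at least half of the $g$-sphere of radius $t$ about this point lies in the $d_k$-ball of radius $(a_k+\eta)t$. The unit neighborhood of that half has $g$-volume at least $ce^{\htop(g)t}$. Hence $\htop(g_k)\geq\htop(g)/(a_k+\eta)$ for every $\eta>0$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:C0}
Theorem~\ref{B}(2) holds. Moreover, if $M$ is a quaternionic or Cayley hyperbolic manifold of dimension at least $8$, then every negatively curved metric $g$ on $M$ has a $C^0$ neighborhood in which the metric entropy of non-positively curved metrics is bounded away from zero.
\end{corollary}

\begin{proof}
The first statement follows from Lemma~\ref{lem:harmonic} and Theorem~\ref{thm:obstruction}. If the second fails, then $R_g\in\cC$, so $g$ has non-positive curvature operator. Corlette \cite{Corlette} proved that every harmonic map from $M$, with its locally symmetric metric $g_0$, to such a target is totally geodesic. A harmonic map homotopic to the identity is thus a local homothety from $g_0$ to $g$. This contradicts Lemma~\ref{lem:cone}(3).
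\end{proof}

\section{Metrics of almost minimal topological entropy}\label{s:corner}

In this section, $(M,g_0)$ is quaternionic or Cayley hyperbolic, with $n\geq8$ and curvature in $[-4,-1]$. In particular, $M$ is orientable.

We recall the natural maps of Besson, Courtois and Gallot \cite{BCG1,BCG2}; see \cite{Ruan} for the Cayley case. Let $g$ be a metric on $M$, and let $s$ be larger than its volume entropy. There is a $C^1$ map $F\colon(M,g)\to(M,g_0)$, homotopic to the identity, such that at each point $x$
\begin{equation}\label{natural}
dF=s\,\mathsf K^{-1}\mathsf H^{1/2}\mathsf Q\,\mathsf H'^{\,1/2}.
\end{equation}
Here $\|\mathsf Q\|\leq1$, and $\mathsf H'\geq0$ has trace one. The operators $\mathsf H$ and $\mathsf K$ are the averages of $\theta\otimes\theta$ and of $\sqrt{-R_\theta}$, for a probability measure of full support on the unit vectors $\theta$ at $F(x)$. They satisfy
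\begin{equation}\label{det}
\frac{(\det\mathsf H)^{1/2}}{\det\mathsf K}\leq\Big(\frac{\sqrt n}{h_0}\Big)^n,\qquad\text{with equality only if }\mathsf H=\tfrac1n\mathrm{Id}.
\end{equation}
In particular, $|\Jac F|\leq(s/h_0)^n$, so $\htop(g)\geq h_0$ when $g$ is non-positively curved and $\vol(g)=\vol(g_0)$.

Note that $\sqrt{-R_\theta}=\frac13(2\,\mathrm{Id}-2\theta\otimes\theta-R_\theta)$ is quadratic in $\theta$. Hence $\mathsf K$ is a linear function of $\mathsf H$, equal to $\frac{h_0}n\mathrm{Id}$ when $\mathsf H=\frac1n\mathrm{Id}$. Also, $\mathsf K\geq\mathrm{Id}-\mathsf H$.

\begin{lemma}\label{lem:lipschitz}
Let $g_k$ be non-positively curved metrics with $\vol(g_k)=\vol(g_0)$ and $\htop(g_k)\to h_0$. Then there are $(1+o(1))$-Lipschitz maps $(M,g_0)\to(M,g_k)$ homotopic to the identity.
\end{lemma}

\begin{proof}
Let $F_k$ be a natural map of $g_k$ with parameter $s_k\to h_0$. We will invert it on a large set and then smooth the inverse. We write $d$ and $d_k$ for the distances of $g_0$ and $g_k$ on $\widetilde M$, and we use the same letters for objects on $M$ and for their lifts.

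\emph{Step 1: $F_k$ is almost an isometry.} Since $F_k$ has degree one and $|\Jac F_k|\leq1+o(1)$, we have $\int|\Jac F_k-1|\,d\vol_{g_k}\to0$. Let $1-\eta$ be the largest eigenvalue of $\mathsf H$. The smallest eigenvalue of $\mathsf K$ is at least $\eta$, and the others are at least $1/2$. By \eqref{natural},
\[ \|\Lambda^{n-1}dF_k\|\leq C\eta^{(n-4)/2}\leq C,\qquad|\Jac F_k|\leq C\eta^{(n-3)/2}. \]
So, where $|\Jac F_k|$ is close to $1$, the number $\eta$ is bounded below. By compactness and \eqref{det}, $\mathsf H$ and $\mathsf H'$ are then close to $\frac1n\mathrm{Id}$, and $\mathsf Q$ and $dF_k$ are close to isometries. It follows that
\[ \int\big|\,\|\Lambda^{n-1}dF_k\|-1\big|\,d\vol_{g_k}\to0. \]
Replacing $F_k$ by a smooth $C^1$ approximation preserves both integral limits.

Every point has a preimage, and $\int|\Jac F_k|\to\vol(g_0)$. By the area formula, the set $\Omega_k$ of regular values with exactly one preimage satisfies $\vol(M\setminus\Omega_k)\to0$. For the same reason, the measure
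\[ w_k=(F_k)_*\big(\|\Lambda^{n-1}dF_k\|\vol_{g_k}\big) \]
converges to $\vol=\vol_{g_0}$ in total variation. Let $\Phi_k=F_k^{-1}$ on $\Omega_k$.

\emph{Step 2: the inverse is almost short on most pairs.} For $y,y'\in\widetilde M$ with $d(y,y')\leq1$, let $L_k(y,y')$ be the $g_k$-length of the preimage of the segment $(y,y']$. Let $J(r)$ be the density of the volume of $g_0$ in polar coordinates. The radial projection $\pi_y$ onto the unit sphere at $y$ has $(n-1)$-Jacobian $1/J(d(y,\cdot))$. For a Borel set $S$ of directions and $t\leq1$, the coarea formula for $\pi_y\circ F_k$ gives
\[ \int_SL_k(y,\exp_yt\theta)\,d\theta\leq\int_{\exp_y((0,t]S)}\frac{dw_k(z)}{J(d(y,z))}. \]
With $\vol$ in place of $w_k$, the right-hand side equals $t|S|$. Take for $S$ the set where $L_k>t$, and integrate in $t$ and over $y$ in a fundamental domain $\mathcal D$. Since $1/J(d(\cdot,z))$ is locally integrable, we get
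\[ \int_{\mathcal D}\int_{B(y,1)}\big(L_k(y,y')-d(y,y')\big)_+\,dy'\,dy\leq C|w_k-\vol|(M)\longrightarrow0. \]

Suppose that $y,y'\in\Omega_k$ and that the direction of $y'$ is a regular value of $\pi_y\circ F_k$. By Sard's theorem, this covers almost every pair in $\Omega_k$. The preimage of $[y,y']$ is then a compact $1$-manifold whose boundary consists of $\Phi_ky$ and $\Phi_ky'$. These two points lie on the same arc, so $d_k(\Phi_ky,\Phi_ky')\leq L_k(y,y')$.

\emph{Step 3: from most pairs to all pairs.} By Step 2 and Markov's inequality, there are $\eta_k\to0$ and $\pi_1(M)$-invariant Borel sets $\Omega_k'\subset\Omega_k$, with $\vol(M\setminus\Omega_k')\to0$, that have the following property. If $y\in\Omega_k'$, then all $z\in B(y,1)$ outside a set of volume $\eta_k$ belong to $\Omega_k$ and satisfy
\[ d_k(\Phi_ky,\Phi_kz)\leq d(y,z)+\eta_k. \]
If $y,y'\in\Omega_k'$ and $d(y,y')\leq3/4$, some $z$ within $C\eta_k^{1/n}$ of $y$ works for both points. Hence $d_k(\Phi_ky,\Phi_ky')\leq d(y,y')+o(1)$.

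The set $\Omega_k'$ is $o(1)$-dense. Composing $\Phi_k$ with an equivariant Borel choice of a nearby point of $\Omega_k'$, we obtain equivariant maps $\Theta_k\colon\widetilde M\to\widetilde M$ and $\eps_k\to0$ such that
\begin{equation}\label{coarse}
d_k(\Theta_ky,\Theta_ky')\leq d(y,y')+\eps_k\qquad\text{whenever }d(y,y')\leq1/2.
\end{equation}

\emph{Step 4: smoothing.} Fix $r<1/8$. Let $\psi_y$ be a smooth radial probability density supported in $B(y,r)$, with the same profile for all $y$. Let $f(y)$ be the barycenter of $(\Theta_k)_*(\psi_y\vol)$ in the Hadamard manifold $(\widetilde M,g_k)$. The map $f$ is equivariant. Barycenters are $1$-Lipschitz for the $L^1$ Wasserstein distance \cite[Theorem 6.3]{Sturm}, so
\[ d_k(f(y),f(y'))\leq\sup_b\int(b\circ\Theta_k)(\psi_y-\psi_{y'}), \]
where $b$ ranges over the $1$-Lipschitz functions for $d_k$.

Let $d(y,y')\leq r$. By \eqref{coarse}, on $B(y,2r)$ the function $b\circ\Theta_k$ is within $\eps_k$ of the $1$-Lipschitz function $\inf_{z\in B(y,2r)}\big(b(\Theta_kz)+d(z,\cdot)\big)$. The transvection from $y$ to $y'$ sends $\psi_y$ to $\psi_{y'}$, and it moves the points of $B(y,r)$ by at most $(1+Cr)d(y,y')$. Also, $\|\psi_y-\psi_{y'}\|_{L^1}\leq C_rd(y,y')$. Thus $f$ is $(1+Cr+C_r\eps_k)$-Lipschitz. It remains to let $r\to0$ slowly with $k$.
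\end{proof}

\begin{theorem}\label{thm:corner}
Theorem~\ref{A}(2) holds.
\end{theorem}

\begin{proof}
Otherwise, there are non-positively curved metrics $g_k$ with $\vol(g_k)=\vol(g_0)$, $\htop(g_k)\to h_0$ and $\hm(g_k)\to0$. Lemmas~\ref{lem:lipschitz} and \ref{lem:harmonic} and Theorem~\ref{thm:obstruction} give $R_{g_0}\in\cC$. This contradicts Lemma~\ref{lem:cone}(3).
\end{proof}

\section{Metric entropy in a fixed conformal class}\label{s:conformal}

When $n\geq3$, the curvature controls the whole Hessian of a conformal factor, and not only its trace. We will see that this prevents the curvature from hiding from geodesics. The first lemma says that it has to hide if the metric entropy is small.

\begin{lemma}\label{lem:invisible}
Let $g_k$ be non-positively curved metrics with $\int|R_{g_k}|\,d\lambda\leq C$ and $\hm(g_k)\to0$. Then $\int_0^1|R_{g_k}|(\varphi_tv)\,dt\to0$ in probability for the Liouville measures.
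\end{lemma}

\begin{proof}
Both $H\circ\varphi_1$ and $\int_0^1H\circ\varphi_t\,dt$ have mean $\hm(g_k)$. By the last inequality of Lemma~\ref{lem:riccati}, $\int_0^1\kappa\circ\varphi_t\,dt\to0$ in probability.

At each point, $\kappa$ is a non-negative quadratic form with an eigenvalue at least $c|R|$. So the proportion of directions with $\kappa<\delta|R|$ is at most $C\sqrt\delta$. Hence $\int_0^1|R|\,dt$ is at most $\delta^{-1}\int_0^1\kappa\,dt$ plus a non-negative term of mean at most $C\sqrt\delta$. Let $k\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{theorem}\label{thm:conformal}
Theorem~\ref{D} holds.
\end{theorem}

\begin{proof}
The scalar curvature of $\sigma$ is non-positive and not identically zero. After a conformal change by the first eigenfunction of the conformal Laplacian, we may assume that $\Scal_\sigma<0$; we will use nothing else about $\sigma$. Let $g=e^{2u}\sigma\in[\sigma]^\leq_A$, and put $\alpha=(n-2)/2$ and $\psi=e^{\alpha u}$. Constants do not depend on $g$.

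\emph{Step 1: a priori bounds.} In this step, derivatives and integrals refer to $\sigma$ unless indicated. We have
\[ \Scal_ge^{2u}\psi=-\tfrac{4(n-1)}{n-2}\Delta\psi+\Scal_\sigma\psi. \]
So $\Delta\psi\geq-C\psi$. Together with $\int\psi^{2n/(n-2)}=A$, this gives $\psi\leq C$, and then $\int\psi\geq c$. Multiplying the equation by $\psi$ and integrating gives
\[ \int|R_g|\,d\vol_g\leq-C\int\Scal_g\,d\vol_g\leq C. \]

The conformal change formula for $\Ric_g(\nabla u,\nabla u)\leq0$ gives
\[ \operatorname{div}(|du|^{n-2}\nabla u)\geq-C|du|^{n-2}. \]
(For this link with the $n$-Laplacian, see \cite{MQ}.) Multiply by $e^{\alpha u/2}$, integrate by parts, and use H\"older's inequality. We obtain
\begin{equation}\label{Ln}
\int e^{\alpha u/2}(1+|du|_\sigma^n)\,d\vol_\sigma\leq C.
\end{equation}

\emph{Step 2: a bounded vector field.} From now on, derivatives and norms refer to $g$ unless indicated. The Schouten tensors of $\sigma$ and $g$ are related by
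\begin{equation}\label{schouten}
\nabla^2u=S_\sigma-S_g-du\otimes du+\tfrac12|du|^2g,\qquad|S_g|\leq C|R_g|.
\end{equation}
For $Y=e^{-\alpha u}\nabla u$, this gives $\nabla Y=P-e^{-\alpha u}S_g$, where
\[ P=e^{-\alpha u}\Big(S_\sigma-\tfrac n2\,du\otimes du+\tfrac12|du|^2g\Big). \]
The gradient terms have trace zero, so
\[ \int\tr P\,d\vol_g=\frac1{2(n-1)}\int\psi\Scal_\sigma\,d\vol_\sigma\leq-c. \]
Moreover, $|P|\leq Cp$, where $p=e^{-(\alpha+2)u}(1+|du|_\sigma^2)$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $L\geq1$, put
\[ Z=\chi(-u/L)\,\chi(|du|_\sigma/L)\,Y. \]
We differentiate $Z$, using $|du|_\sigma=e^u|du|$, and replace $\nabla^2u$ by \eqref{schouten}. Collecting in $Q'$ the terms that contain $S_g$, we get $\nabla Z=Q+Q'$. On the support of $Z$, we have $e^u|Y|/L\leq2e^{-\alpha u}$. Hence $|Q|\leq Cp$, with $C$ independent of $L$, and $Q=P$ outside
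\[ \Omega_L=\{u<-L\}\cup\{|du|_\sigma>L\}. \]
On the support of $Z$, we also have $u\geq-2L$ and $|du|_\sigma\leq2L$. Therefore
\[ |Z|+|Q|\leq C_L,\qquad|Q'|\leq C_L|R_g|. \]
By \eqref{Ln},
\[ \int_{\Omega_L}p\,d\vol_g=\int_{\Omega_L}e^{\alpha u}(1+|du|_\sigma^2)\,d\vol_\sigma\leq C\big(e^{-\alpha L/2}+L^{2-n}\big). \]
Since $n\geq3$, we can fix $L$, independently of $g$, so that $\int\tr Q\,d\vol_g\leq-c$.

\emph{Step 3: conclusion.} For a unit vector $v$, let
\[ D(v)=\int_0^1Q'(\varphi_tv,\varphi_tv)\,dt=\langle Z,\varphi_1v\rangle-\langle Z,v\rangle-\int_0^1Q(\varphi_tv,\varphi_tv)\,dt. \]
The second expression shows that $|D|\leq C_L$ and that
\[ \int D\,d\lambda=-\frac1{nA}\int\tr Q\,d\vol_g\geq c. \]
If $\hm\to0$ along a sequence in $[\sigma]^\leq_A$, the first expression and Lemma~\ref{lem:invisible} show that $D\to0$ in probability. As $D$ is bounded, its mean tends to $0$, a contradiction.
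\end{proof}

\section{Further questions}\label{s:questions}

\subsection{Far from the minimum of the topological entropy}
On a quaternionic or Cayley hyperbolic manifold, we bound $\hm$ from below near the minimum of $\htop$, near each negatively curved metric, and in each conformal class. We do not prove a bound on the whole space of metrics. Our argument needs harmonic maps that do not collapse a set of positive measure.

\begin{question}
Is $\hm$ bounded away from zero on the negatively curved metrics of unit volume on such a manifold?
\end{question}

\subsection{The boundary of the cone}
Theorem~\ref{B} leaves open the metrics whose curvature touches the boundary of $\cC$. Theorem~\ref{thm:flex} covers those that are split, such as the complex hyperbolic ones.

\begin{question}
Is every negatively curved metric of non-positive cosectional curvature a $C^0$ limit of negatively curved metrics with $\hm\to0$?
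\end{question}

\subsection{Possible values of entropies}
Gong \cite[Conjecture 1.13]{Gong} conjectured that, on a negatively curved locally symmetric manifold, every value of $\htop$ above the minimum is attained in negative curvature with fixed volume. Theorem~\ref{C} gives this for a finite cover of each real hyperbolic manifold.

\begin{question}
Does Theorem~\ref{C} hold without passing to a finite cover?
\end{question}

\begin{thebibliography}{BCG96}

\bibitem[BW89]{BW} W.~Ballmann and M.~Wojtkowski, \emph{An estimate for the measure theoretic entropy of geodesic flows}, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem[BE17]{BE1} T.~Barthelm\'e and A.~Erchenko, \emph{Flexibility of geometrical and dynamical data in fixed conformal classes}, arXiv:1709.09234.

\bibitem[BE19]{BE2} T.~Barthelm\'e and A.~Erchenko, \emph{Geometry and entropies in a fixed conformal class on surfaces}, arXiv:1902.02896.

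\bibitem[BCG95]{BCG1} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[BCG96]{BCG2} G.~Besson, G.~Courtois and S.~Gallot, \emph{Minimal entropy and Mostow's rigidity theorems}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[BK78]{BK} J.-P.~Bourguignon and H.~Karcher, \emph{Curvature operators: pinching estimates and geometric examples}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[CDM97]{CDM} R.~Charney, M.~Davis and G.~Moussong, \emph{Nonpositively curved, piecewise Euclidean structures on hyperbolic manifolds}, Michigan Math. J. 44 (1997).

\bibitem[Cor92]{Corlette} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem[DOZ99]{DOZ} M.~Davis, B.~Okun and F.~Zheng, \emph{Piecewise Euclidean structures and Eberlein's rigidity theorem in the singular case}, Geom. Topol. 3 (1999).

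\bibitem[DR16]{DR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem[ES64]{ES} J.~Eells and J.~H.~Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).

\bibitem[EK19]{EK} A.~Erchenko and A.~Katok, \emph{Flexibility of entropies for surfaces of negative curvature}, Israel J. Math. 232 (2019).

\bibitem[Fla95]{Flaminio} L.~Flaminio, \emph{Local entropy rigidity for hyperbolic manifolds}, Comm. Anal. Geom. 3 (1995).

\bibitem[FM82]{FM} A.~Freire and R.~Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. 69 (1982).

\bibitem[GR25]{GR} L.~Gennaioli and F.~Rindler, \emph{Concentration phenomena and the vanishing mass conjecture}, preprint, 2025.

\bibitem[Gon26]{Gong} W.~Gong, \emph{Persistent entropy of Floer persistence barcodes}, arXiv:2606.19071.

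\bibitem[Hum24]{Humbert} T.~Humbert, \emph{Katok's entropy conjecture near real and complex hyperbolic metrics}, arXiv:2409.11197.

\bibitem[Kat82]{Katok} A.~Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[MQ21]{MQ} S.~Ma and J.~Qing, \emph{On $n$-superharmonic functions and some geometric applications}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem[Man79]{Manning} A.~Manning, \emph{Topological entropy for geodesic flows}, Ann. of Math. 110 (1979).

\bibitem[Ope26]{OAI} OpenAI, \emph{Entropy equality and local symmetry in negative curvature}, preprint, 2026.

\bibitem[Pet03]{Petrunin} A.~Petrunin, \emph{Polyhedral approximations of Riemannian manifolds}, Turkish J. Math. 27 (2003); arXiv:2207.07559.

\bibitem[Rua24]{Ruan} Y.~Ruan, \emph{The Cayley hyperbolic space and volume entropy rigidity}, Math. Z. (2024).

\bibitem[Son25]{Song} A.~Song, \emph{Entropy and stability of hyperbolic manifolds}, Geom. Funct. Anal. (2025).

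\bibitem[SW60]{SW} E.~M.~Stein and G.~Weiss, \emph{On the theory of harmonic functions of several variables, I}, Acta Math. 103 (1960).

\bibitem[Stu03]{Sturm} K.-T.~Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\end{thebibliography}

\end{document}
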